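\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\CP}{\mathbb C\mathbf P}
\newcommand{\cC}{\mathcal C}
\newcommand{\wt}{\widetilde}

\begin{document}
\title[Smooth structures on complex projective spaces]{Smooth structures on complex projective spaces of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hou, Kong and Xu conjectured that $\CP^n$ admits an exotic smooth structure for every $n>3$, and proved this for a set of $n$ of density one. We show that the conjecture has at most finitely many exceptions: it holds for all $n\geq 10^{21}$. The number of diffeomorphism types of smooth manifolds PL-homeomorphic to $\CP^n$, or to any given smooth homotopy $\CP^n$, is at least $\exp((\frac12-o(1))n^{1/3})$. We also determine the $p$-torsion in the group of smoothings of $\CP^n$ for every prime $p\geq (n+1)^{1/3}+1$.
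\end{abstract}

\maketitle

\section{Introduction}

The work of Kervaire and Milnor \cite{KM} reduced the enumeration of smooth structures on spheres to problems in stable homotopy theory. Wang and Xu \cite{WX} have conjectured that, above dimension four, only five spheres have a unique smooth structure. The same question can be asked for the complex projective spaces, which have been a test case for surgery theory since the work of Sullivan \cite{Su} and Brumfiel \cite{Br}.

A smooth structure on $\CP^n$ is \emph{exotic} if the resulting manifold is not diffeomorphic to $\CP^n$. Farrell and Jones \cite{FJ} used connected sums of $\CP^{4k+1}$ with homotopy spheres in their construction of negatively curved manifolds, and Basu and Kasilingam \cite{BK} studied such connected sums in other dimensions. The expected answer was recently formulated by Hou, Kong and Xu.

\begin{conjecture}[\cite{HKX}]\label{conj:HKX}
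For every $n>3$, the manifold $\CP^n$ admits an exotic smooth structure.
\end{conjecture}

They relate the group of smoothings to the stable cohomotopy of $\CP^n$ and apply computations at chromatic height two. In this way they prove the conjecture for a set of $n$ of natural density one, and for all $n>3$ in $266$ of the congruence classes modulo $288$. These results leave open the possibility of infinitely many exceptions.

\smallskip
Our first result rules this out. For a closed smooth manifold $X$, let $s(X)$ be the number of diffeomorphism classes of smooth manifolds which are PL-homeomorphic to $X$.

\begin{thma}
If $n\geq 10^{21}$, then $\CP^n$ admits an exotic smooth structure. More precisely, every closed smooth manifold $X$ homotopy equivalent to $\CP^n$ satisfies
\[ s(X)\geq \exp\Bigl(\frac{n^{1/3}}{200\log n}\Bigr). \]
\end{thma}

In particular, only finitely many complex projective spaces have a unique smooth structure. Without an explicit threshold, we can remove the logarithm.

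\begin{thmb}
For every $\delta>0$ and all sufficiently large $n$, every closed smooth manifold $X$ homotopy equivalent to $\CP^n$ satisfies
$s(X)\geq \exp\bigl((\tfrac12-\delta)\,n^{1/3}\bigr)$.
\end{thmb}

The proof of Theorem B has a consequence for transformation groups.

\begin{corollary}\label{cor:circle}
For all sufficiently large $n$, the standard sphere $S^{2n+1}$ admits a smooth free circle action which is topologically conjugate, but not smoothly conjugate, to the Hopf action.
\end{corollary}

These results rest on an exact calculation at large primes. Let $\cC(X)$ denote the finite abelian group of concordance classes of smoothings of the PL-manifold underlying $X$.

\begin{definition}\label{def:good}
Put $N=n+1$. An odd prime $p$ is \emph{good} for $n$ if the integer $T=\lceil N/(p^2-1)\rceil$ satisfies
\begin{enumerate}
\item[(a)] $T\leq p-2$,
\item[(b)] $N>T(p^2-p-1)$, and
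\item[(c)] $p$ does not divide $N+T$.
\end{enumerate}
\end{definition}

\begin{thmc}
Let $n\geq 3$, and let $p$ be an odd prime with $n+1\leq (p-2)(p^2-1)$. Then
\[ \cC(\CP^n)_{(p)}\cong
\begin{cases} \bZ/p & \text{if $p$ is good for $n$,}\\ 0&\text{otherwise.}\end{cases} \]
Each non-zero element of this group is an exotic smooth structure, and is obtained by regluing the tubular neighbourhoods of two complementary linear subspaces of $\CP^n$.
\end{thmc}

We do not prove Conjecture \ref{conj:HKX} in full. Theorem C gives a simple test for any individual $n$, but the test can fail: no prime is good for $7\leq n\leq 18$. We have made no effort to optimize the bound $10^{21}$. Two problems remain.

\begin{question}
Does Conjecture \ref{conj:HKX} hold in the finite range $4\leq n<10^{21}$? What is the order of growth of $\log s(\CP^n)$?
\end{question}

\smallskip
We first recall a related construction. To construct involutions on Kervaire manifolds, Crowley and Hambleton \cite{CH} alter the gluing map of a twisted double by a pinch map which factors through an embedded projective space. They show by $S$-duality that the normal invariant of the pinch map factors through the Thom space of the normal bundle of this projective space \cite[Lemma 7.4]{CH}. The invariant vanishes in $G/PL$, and it is detected in $G/O$ by a product in the stable stems, carried by the lowest cells of the Thom space \cite[\S\S 8, 11]{CH}.

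We now describe the method. In Section \ref{sec:smoothings} we consider a similar Thom space for a linear subspace $\CP^{n-k}\subset \CP^n$, working at an odd prime $p$. If $n-k\leq p-2$, then the Thom space is $p$-locally a wedge of spheres, and any $p$-primary element of the $2k$-stem defines a smoothing of $\CP^n$. In Section \ref{sec:thmC} we apply this to Toda's products $\beta_1^i\beta_t$, and show that the resulting smoothings are non-trivial.

The main point is that these products are very closely spaced. Each of them accounts for $p-1$ consecutive values of $n$, and neighbouring products have degrees which differ by $2p$. As $n$ approaches $p^3$, a single prime therefore accounts for nearly every dimension. In Section \ref{sec:thmA} we show that, among the primes slightly larger than $n^{1/3}$, some must be good for $n$. The device of choosing the prime according to the dimension goes back at least to the work of Rees \cite{Re} and Smith \cite{Sm} on rank two bundles over $\CP^n$. Section \ref{sec:thmB} contains the proofs of Theorem B and Corollary \ref{cor:circle}.

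\section{Smoothings and tangential normal invariants}\label{sec:smoothings}

We begin with some standard facts from smoothing theory and surgery (see \cite{HM}, \cite{MM}). For a compact smooth manifold $X$ there is a bijection $\cC(X)\cong [X,PL/O]$, which is natural for restriction to codimension zero submanifolds. Concordant smoothings are diffeomorphic. A smoothing $M$ of a closed manifold $X$ comes with a homotopy equivalence $M\to X$, and its image under
\[ \eta\colon [X,PL/O]\to [X,G/O] \]
is the normal invariant of this homotopy equivalence.

We give $SG$, $G/O$, $G/PL$ and $PL/O$ their Whitney sum infinite loop space structures, so that the exact sequences below consist of abelian groups. The homotopy groups of $SG$ and $PL/O$ are finite. The group $\pi_i(G/PL)$, $i>0$, is $\bZ,0,\bZ/2,0$ for $i\equiv 0,1,2,3 \pmod 4$.

Let $\wt\pi^0(A)=[A,Q_0S^0]$ be the reduced stable cohomotopy of a finite connected complex $A$. The loop product with the identity map is a homotopy equivalence $[1]\ast\colon Q_0S^0\to SG$. Each of these two spaces is the product of its localizations at the various primes. Hence $[1]\ast$ induces a natural bijection
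\[ \wt\pi^0(A)_{(p)}\cong [A,SG]_{(p)} \]
which preserves the zero elements. We write $i\colon SG\to G/O$ for the canonical map.

\begin{lemma}\label{lem:torsion}
Let $A$ be a finite connected complex with cells only in even dimensions, and let $p$ be an odd prime.
\begin{enumerate}
\item The map $\eta\colon [A,PL/O]\to[A,G/O]$ is injective.
\item The maps $\eta$ and $i_*$ take $[A,PL/O]_{(p)}$ and $[A,SG]_{(p)}$ isomorphically onto the $p$-torsion subgroup of $[A,G/O]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the exact sequences
\begin{gather*}
[A,\Omega(G/PL)]\to [A,PL/O]\xrightarrow{\ \eta\ }[A,G/O]\to [A,G/PL],\\
[A,SO]\to[A,SG]\xrightarrow{\ i_*\ }[A,G/O]\to [A,BSO].
\end{gather*}
Since $G/PL$ has no homotopy in odd degrees, $[A,\Omega(G/PL)]=0$. This proves (1).

After localization at $p$, the homotopy groups of $G/PL$ and $BSO$ are torsion free and lie in even degrees. By obstruction theory, $[A,G/PL]$ and $[A,BSO]$ have no $p$-torsion, and $[A,SO]_{(p)}=0$. The groups $[A,PL/O]$ and $[A,SG]$ are finite, so (2) follows from the two sequences.
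\end{proof}

For $A$ as in the lemma, we obtain a natural bijection
\[ \sigma\colon \wt\pi^0(A)_{(p)}\to [A,PL/O]_{(p)},\qquad \eta(\sigma(u))=i_*([1]\ast u), \]
with $\sigma(0)=0$. Next we pass from concordance to diffeomorphism.

\begin{lemma}\label{lem:count}
Let $n\geq 3$.
\begin{enumerate}
\item Every non-zero element of $\cC(\CP^n)$ is an exotic smooth structure.
\item If $X$ is a closed smooth manifold homotopy equivalent to $\CP^n$, then $s(X)\geq \frac12|\cC(\CP^n)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
By cellular approximation, $[\CP^n,\CP^n]=[\CP^n,\CP^\infty]=\bZ$. Thus $\CP^n$ has exactly two homotopy classes of self-equivalences, represented by the identity and by complex conjugation. Both are diffeomorphisms. If a smoothing $M$ is diffeomorphic to $\CP^n$, then the homotopy equivalence $M\to \CP^n$ is therefore homotopic to a diffeomorphism, and its normal invariant vanishes. Now (1) follows from Lemma \ref{lem:torsion}(1).

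For (2), note that $\cC(X)\cong[X,PL/O]\cong\cC(\CP^n)$. A given smooth manifold $M$ admits at most two homotopy classes of homotopy equivalences $M\to X$. Hence the smoothings of $X$ which are diffeomorphic to $M$ have at most two different normal invariants. By Lemma \ref{lem:torsion}(1), they lie in at most two concordance classes.
\end{proof}

We now describe the smoothings which will be used. Let $t\colon Y=\CP^{n-k}\subset \CP^n$ be a linear subspace, with normal bundle $\nu_t$, and let $Y'=\CP^{k-1}$ be a complementary subspace. Then
\[ \CP^n=W\cup W', \]
where $W$ and $W'$ are closed tubular neighbourhoods of $Y$ and $Y'$ with a common boundary. Let
\[ t^!\colon \CP^n\to T(\nu_t)=W/\partial W\simeq \CP^n/\CP^{k-1} \]
be the collapse map to the Thom space.

\begin{proposition}\label{prop:reglue}
Let $p$ be an odd prime, and suppose that $k\leq n\leq k+p-2$ and $n<2k$.
\begin{enumerate}
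\item Every $p$-primary element $b\in\pi^S_{2k}$ extends from the bottom cell to a class $u\in\wt\pi^0(T(\nu_t))_{(p)}$.
\item The smoothing $\sigma(u\circ t^!)\in\cC(\CP^n)$ is diffeomorphic to $W\cup_gW'$, for some diffeomorphism $g\colon\partial W\to\partial W'$.
\end{enumerate}
\end{proposition}

\begin{proof}
The Thom space has one cell in each of the dimensions $2k,2k+2,\dots,2n$. Its stable attaching maps involve only odd stems of degree at most $2(n-k)-1\leq 2p-5$, and these have no $p$-torsion. So $T(\nu_t)$ is stably and $p$-locally a wedge of spheres, which proves (1).

By naturality, $\sigma(u\circ t^!)=\sigma(u)\circ t^!$. This class is trivial on $W'$. It is also trivial on $W\simeq Y$, because $\dim Y=2(n-k)<2k$ and $T(\nu_t)$ is $(2k-1)$-connected. The smoothing is therefore the union, along their boundaries, of manifolds diffeomorphic to $W$ and $W'$.
\end{proof}

\begin{remark}
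Let $\nu$ be the stable normal bundle of $\CP^n$. The $S$-dual of $u$ is a bordism class of $2n$-dimensional normal maps to $(Y,t^*\nu)$. If we add such a normal map to the identity of $\CP^n$, we obtain a degree one tangential normal map with normal invariant $[1]\ast(u\circ t^!)$; see \cite[\S\S 6--7]{CH} and \cite[\S 2]{MTW}. When the added manifold is a sphere, this is the formula of \cite[Lemma 7.4]{CH} for a pinch map. Our definition of the smoothing has the same form.
\end{remark}

\section{The proof of Theorem C}\label{sec:thmC}

Fix an odd prime $p$, let $q=2(p-1)$, and write $\pi_i=\pi_i^S\otimes\bZ_{(p)}$. Recall that $\alpha_1\in\pi_{q-1}$ is detected by the Steenrod operation $P^1$, and that Toda's element $\beta_t$ has degree $2t(p^2-1)-2p$. For $1\leq j\leq T\leq p-2$, put
\[ k(T,j)=T(p^2-1)-jp,\qquad b_{T,j}=\beta_1^{\,j-1}\beta_{T-j+1}\in\pi_{2k(T,j)}. \]
We need the following part of Toda's computation.

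\begin{theorem}[{Toda \cite[Theorem 4.15]{To}; see also \cite[\S 4.4]{Ra}}]\label{thm:Toda}
In the range $0<i<2(p-2)(p^2-1)$, the groups $\pi_i$ are the direct sum of
\begin{enumerate}
\item the image of the $J$-homomorphism, which lies in degrees $i\equiv -1\pmod q$,
\item a copy of $\bZ/p$ generated by $b_{T,j}$, for each $1\leq j\leq T\leq p-2$, and
\item a copy of $\bZ/p$ generated by $\alpha_1b_{T,j}$, for each $1\leq j\leq T\leq p-2$.
\end{enumerate}
\end{theorem}

For the rest of this section we assume that $n+1\leq(p-2)(p^2-1)$, so that all the positive stems of degree at most $2n+1$ lie in this range.

We use the Atiyah--Hirzebruch spectral sequence for the reduced $p$-local stable cohomotopy of $\CP^n$. Let $x\in H^2(\CP^n)$ be a generator. The $E_2$-term is spanned by the classes $a\,x^s$, with $a\in\pi_i$ and $1\leq s\leq n$. Such a class has degree $2s-i$, and the differentials raise the degree by one. As in the proof of Proposition \ref{prop:reglue}, the complexes $\CP^{s+p-2}/\CP^{s-1}$ split $p$-locally, so $d_r=0$ for $r<q$. Since $P^1x^s=s\,x^{s+p-1}$, we have, up to a unit,
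\begin{equation}\label{eq:dq}
d_q(a\,x^s)=s\,\alpha_1a\,x^{s+p-1}.
\end{equation}

\begin{lemma}\label{lem:cycles}
Every class of degree $-1$ is a permanent cycle.
\end{lemma}

\begin{proof}
Such a class is a sum of terms $a\,x^s$ with $a\in\pi_{2s+1}$. By Theorem \ref{thm:Toda}, there are two cases to consider.

Suppose first that $a$ is the image of a class $a'\in\pi_{2s+1}(SO)_{(p)}$. The complex $\Sigma(\CP^n/\CP^{s-1})$ has cells only in odd dimensions, and $SO_{(p)}$ has no homotopy in even degrees. Hence $a'$ extends from the bottom cell over this complex. Composing the extension with
\[ SO_{(p)}\xrightarrow{\ J\ } SG_{(p)}\simeq (Q_0S^0)_{(p)}, \]
we obtain a $p$-local stable cohomotopy class of degree $-1$ on $\CP^n/\CP^{s-1}$ which restricts to $a$ on the bottom cell. So $a\,x^s$ is a permanent cycle.

Now suppose that $a=\alpha_1b_{T,j}$. Then $s=k+p-2$, where $k=k(T,j)$. By \eqref{eq:dq},
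\[ d_q(b_{T,j}\,x^{k-1})=(k-1)\,\alpha_1b_{T,j}\,x^{s}. \]
We have $k-1\equiv -(T+1)\not\equiv 0\pmod p$, because $1\leq T\leq p-2$. Thus $a\,x^s$ is a boundary, and in particular a permanent cycle.
\end{proof}

\begin{proposition}\label{prop:cohomotopy}
There is at most one pair $(T,j)$, with $1\leq j\leq T\leq p-2$, such that
\begin{equation}\label{eq:window}
k(T,j)\leq n\leq k(T,j)+p-2.
\end{equation}
If there is such a pair, then $\wt\pi^0(\CP^n)_{(p)}\cong\bZ/p$, with a generator represented by $b_{T,j}\,x^{k(T,j)}$. Otherwise $\wt\pi^0(\CP^n)_{(p)}=0$.
\end{proposition}

\begin{proof}
The integers $k(T,j)$ belonging to distinct pairs differ by at least $p$. This is clear for a fixed $T$. In general it follows from
\[ k(T+1,T+1)-k(T,1)=p^2-1-Tp\geq p. \]
This proves the first assertion.

By Theorem \ref{thm:Toda}, the $E_2$-term in degree zero has a basis consisting of the classes $b_{T,j}\,x^k$ with $k=k(T,j)\leq n$. By Lemma \ref{lem:cycles}, none of them is hit by a differential. If $k+p-1\leq n$, then \eqref{eq:dq} gives
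\[ d_q(b_{T,j}\,x^k)=k\,\alpha_1b_{T,j}\,x^{k+p-1}. \]
This is non-zero, since $k\equiv -T\not\equiv0\pmod p$ and $\alpha_1b_{T,j}\neq0$. If $k+p-1>n$, then all differentials on $b_{T,j}\,x^k$ vanish for dimensional reasons. So the class survives exactly when \eqref{eq:window} holds.
\end{proof}

\begin{lemma}\label{lem:good}
There is a pair $(T,j)$ satisfying \eqref{eq:window} if and only if $p$ is good for $n$.
\end{lemma}

\begin{proof}
For $1\leq T\leq p-2$, let $e=T(p^2-1)-N$, where $N=n+1$. Then \eqref{eq:window} says that $(j-1)p<e<jp$. This holds for some $1\leq j\leq T$ if and only if
\[ 0\leq e<Tp\qquad\text{and}\qquad p\nmid e. \]
Since $Tp<p^2-1$, these conditions force $T=\lceil N/(p^2-1)\rceil$. For this value of $T$ we have $e\geq0$. The inequality $e<Tp$ is then condition (b) of Definition \ref{def:good}. Finally, $e\equiv-(N+T)\pmod p$, so $p\nmid e$ is condition (c).
\end{proof}

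\begin{proof}[The proof of Theorem C]
The bijection $\sigma$ shows that $\cC(\CP^n)_{(p)}$ and $\wt\pi^0(\CP^n)_{(p)}$ have the same order. By Proposition \ref{prop:cohomotopy} and Lemma \ref{lem:good}, this order is $p$ if $p$ is good for $n$, and $1$ otherwise. The non-zero elements are exotic by Lemma \ref{lem:count}(1).

Suppose that $p$ is good, and let $k=k(T,j)$ be as in \eqref{eq:window}. Then $k\geq p^2-p-1>p-2$, so $n<2k$. If we apply Proposition \ref{prop:reglue}(1) to the multiples of $b_{T,j}$, the resulting classes $u\circ t^!$ exhaust $\wt\pi^0(\CP^n)_{(p)}$. The last assertion now follows from Proposition \ref{prop:reglue}(2).
\end{proof}

Combining Theorem C with Lemma \ref{lem:count}(2), we obtain the estimate used below.

\begin{corollary}\label{cor:product}
If $X$ is a closed smooth manifold homotopy equivalent to $\CP^n$, with $n\geq3$, then
\[ s(X)\geq \tfrac12\prod_{p\ \text{\rm good for}\ n}p. \]
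\end{corollary}

\begin{remark}
The prime $3$ is good exactly for $n=5,6$. The prime $5$ is good exactly for $n$ in the intervals $[19,22]$, $[38,41]$, $[43,46]$, $[57,60]$, $[62,65]$ and $[67,70]$. For a larger example, take $n=10^6$ and $p=103$. Then $T=95$ and $j=76$, and the element $\beta_1^{75}\beta_{20}$ gives an exotic smooth structure on $\CP^n$ which is standard away from a neighbourhood of a linear $\CP^{68}$.
\end{remark}

\section{The proof of Theorem A}\label{sec:thmA}

Let $N=n+1$ and $P=N^{1/3}$, and write $T(p)=\lceil N/(p^2-1)\rceil$. Since
\[ (p-2)(p^2-1)\geq(p-1)^3\qquad\text{for } p\geq3, \]
condition (a) of Definition \ref{def:good} holds for every odd prime $p\geq P+1$.

Near $t=P$, the function $N/(t^2-1)$ has slope close to $-2$. So the integer $T(p)+2p$ changes very slowly with $p$, and we will sort the primes according to its value.

\begin{definition}
The \emph{level} of $p$ is the integer $T(p)+2p=\lceil\phi(p)\rceil$, where
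\[ \phi(t)=\frac{N}{t^2-1}+2t. \]
\end{definition}

\begin{lemma}\label{lem:level}
Suppose that $P\geq 3$. Among the primes $p$ with $P+1\leq p\leq 2P$ which have a given level $c$, at most three are not good for $n$.
\end{lemma}

\begin{proof}
If $p$ fails condition (c), then $p$ divides $N+T(p)+2p=N+c$. We have $c\leq 3p\leq 6P$, so $N+c<(P+1)^3$. Hence $N+c$ has at most two prime factors which are at least $P+1$, and at most two of our primes fail (c).

We claim that only the smallest of our primes can fail (b). Let $p<p'=p+h$ both have level $c$, and put $T=T(p)$ and $T'=T(p')$. Then $T'=T-2h\leq p-2h$, so
\[ T'\Bigl(p+\frac h2\Bigr)\leq (p-2h)\Bigl(p+\frac h2\Bigr)\leq p^2-1. \]
It follows that
\begin{align*}
T'(p'^2-p'-1)&=T'(p^2-1)+T'\bigl((2h-1)p+h(h-1)\bigr)\\
&\leq T'(p^2-1)+(2h-1)\,T'\Bigl(p+\frac h2\Bigr)\\
&\leq (T'+2h-1)(p^2-1)\\
&=(T-1)(p^2-1).
\end{align*}
The last expression is less than $N$, by the definition of $T$. So $p'$ satisfies (b).
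\end{proof}

\begin{lemma}\label{lem:levels}
Let $H>0$. The primes in the interval $(P+1,P+1+H]$ have at most $3H(H+2)/P+2$ different levels.
\end{lemma}

\begin{proof}
We have $\phi'(t)=2-2Nt/(t^2-1)^2$. For $t\geq P+1$,
\[ (t^2-1)^2\geq t(t-1)^3\geq tN, \]
so $\phi'(t)\geq0$. On the other hand,
\[ \phi'(t)\leq 2\Bigl(1-\frac{P^3}{t^3}\Bigr)\leq\frac{6(t-P)}{P}. \]
Thus $\phi$ is monotone on the interval, and it increases there by at most $3H(H+2)/P$.
\end{proof}

The number of levels is quadratic in $H$, while the number of primes is roughly linear. To compare them we use an explicit form of the prime number theorem. Let $\vartheta(y)=\sum_{p\leq y}\log p$.

\begin{theorem}[{Dusart \cite[Theorem 5.2]{Du}}]\label{thm:Dusart}
For all $y\geq 3594641$, we have $|\vartheta(y)-y|<0.2\,y/\log^2y$.
\end{theorem}

\begin{proposition}\label{prop:many}
If $n\geq10^{21}$, then at least $P/(500\log^2P)$ primes larger than $P$ are good for $n$.
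\end{proposition}

\begin{proof}
Let $L=\log P$. Since $P>10^7$, we have $L>16$ and $P/L^2>38000$. Put
\[ H=\frac{P}{18L},\qquad I=(P+1,\,P+1+H]. \]
Then $P+1+H<1.004\,P$, and every prime $p\in I$ satisfies $\log p<1.001\,L$. By Theorem \ref{thm:Dusart},
\[ \sum_{p\in I}\log p\ >\ H-\frac{0.4016\,P}{L^2}\ >\ \Bigl(\frac1{18}-\frac{0.4016}{16}\Bigr)\frac PL\ >\ 0.03045\,\frac PL. \]
Hence $I$ contains more than $0.0304\,P/L^2$ primes.

By Lemmas \ref{lem:level} and \ref{lem:levels}, the number of primes in $I$ which are not good is at most
\[ \frac{9H(H+2)}{P}+6\ =\ \frac{P}{36L^2}+\frac1L+6\ <\ 0.0278\,\frac{P}{L^2}+7. \]
So more than $0.0026\,P/L^2-7$ primes in $I$ are good. This exceeds $0.002\,P/L^2$, because $0.0006\cdot38000>7$.
\end{proof}

\begin{proof}[The proof of Theorem A]
By Proposition \ref{prop:many}, some prime is good for $n$. So $\CP^n$ admits an exotic smooth structure, by Theorem C. Moreover, Corollary \ref{cor:product} gives
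\[ \log s(X)\ \geq\ \frac{P}{500\log P}-\log2\ \geq\ \frac{3\,n^{1/3}}{500\log n}-\log 2. \]
For $n\geq10^{21}$ we have $n^{1/3}/(1000\log n)>\log2$. The right-hand side is therefore at least $n^{1/3}/(200\log n)$.
\end{proof}

\section{The proof of Theorem B}\label{sec:thmB}

We keep the notation $N=n+1=P^3$ and $T=T(p)$. To count the good primes more accurately, we use a special case of an equidistribution estimate of Matom\"aki, Radziwi\l\l, Shao, Tao and Ter\"av\"ainen.

\begin{theorem}[{\cite[\S 1]{MRSTT}}]\label{thm:equi}
Fix an integer $r\geq1$, real numbers $1\leq\lambda<\lambda'\leq2\lambda$, and a smooth function $w$ on $\bR/\bZ$. Then, as $P\to\infty$,
\[ \sum_{\lambda P<p\leq\lambda'P}w\Bigl(\frac N{p^r}\Bigr)=\int_{\lambda P}^{\lambda'P}w\Bigl(\frac N{t^r}\Bigr)\frac{dt}{\log t}+O\Bigl(\frac{P}{\log^2P}\Bigr). \]
\end{theorem}

Substitute $t=P\tau$, so that $N/t^r=P^{3-r}\tau^{-r}$. For $r=1,2$, the Riemann--Lebesgue lemma shows that the integral is
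\[ \Bigl(\int_0^1w+o(1)\Bigr)\frac{(\lambda'-\lambda)P}{\log P}. \]
Thus the numbers $N/p$, and also the numbers $N/p^2$, become equidistributed modulo $1$ as $p$ runs over the primes in $(\lambda P,\lambda'P]$.

\begin{proposition}\label{prop:asymptotic}
Let $\mathcal G_n$ be the set of primes which are good for both $n$ and $n+1$. Then
\[ \liminf_{n\to\infty}\ n^{-1/3}\sum_{p\in\mathcal G_n}\log p\ \geq\ \frac12. \]
\end{proposition}

\begin{proof}
Fix $K>1$ and $0<\epsilon<\frac12K^{-3}$. Divide $(1,K]$ into finitely many intervals $(\lambda,\lambda']$, with $\lambda'\leq2\lambda$ and $\lambda^{-3}-\lambda'^{-3}<\epsilon$. Consider one of them, and let $p\in(\lambda P,\lambda'P]$ be a prime with $p\geq P+2$. Then condition (a) holds for both $n$ and $n+1$. We have $T/p=N/p^3+O(1/P)$, so
\begin{equation}\label{eq:ratio}
\lambda'^{-3}-o(1)\leq T/p\leq\lambda^{-3}+o(1).
\end{equation}
Suppose that
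\begin{enumerate}
\item[(i)] the fractional part of $-N/p^2$ lies in $[\epsilon,\lambda'^{-3}-\epsilon]$, and
\item[(ii)] the distance from $N/p+\lambda^{-3}$ to the nearest integer is at least $2\epsilon$.
\end{enumerate}
We claim that $p\in\mathcal G_n$, once $n$ is sufficiently large.

Let $e=T(p^2-1)-N$. Then $e/(p^2-1)$ is the fractional part of
\[ -\frac N{p^2-1}=-\frac N{p^2}+O\Bigl(\frac1P\Bigr). \]
By (i) and \eqref{eq:ratio}, we have $e/(p^2-1)<T/p$. So $e<Tp$, which is condition (b). By (ii) and \eqref{eq:ratio}, the number $N/p+T/p$ is not an integer, which is condition (c). Hence $p$ is good for $n$. If we replace $N$ by $N+1$, then all the ratios involved change by $o(1)$. The same argument therefore shows that $p$ is good for $n+1$.

By equidistribution, (i) holds for a proportion $\lambda'^{-3}-2\epsilon+o(1)$ of the primes in $(\lambda P,\lambda'P]$, and (ii) fails for a proportion at most $4\epsilon+o(1)$. The prime number theorem now gives
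\[ \sum_{\substack{p\in\mathcal G_n\\ \lambda P<p\leq\lambda'P}}\log p\ \geq\ \bigl(\lambda'^{-3}-6\epsilon-o(1)\bigr)(\lambda'-\lambda)P. \]
Summing over the intervals, we find that the lower limit in the statement is at least
\[ \int_1^K\frac{d\tau}{\tau^3}-7\epsilon(K-1). \]
Now let $\epsilon\to0$, and then let $K\to\infty$.
\end{proof}

\begin{proof}[The proof of Theorem B]
This follows from Proposition \ref{prop:asymptotic} and Corollary \ref{cor:product}.
\end{proof}

\begin{proof}[The proof of Corollary \ref{cor:circle}]
For large $n$, we can choose $p\in\mathcal G_n$ by Proposition \ref{prop:asymptotic}. Distinct integers $k(T,j)$ differ by at least $p$, so \eqref{eq:window} holds for $n$ and for $n+1$ with the same pair $(T,j)$. By Proposition \ref{prop:cohomotopy} and the naturality of $\sigma$, the restriction map
\[ [\CP^{n+1},PL/O]_{(p)}\to[\CP^n,PL/O]_{(p)}\cong\bZ/p \]
is an isomorphism. Let $M$ be the smoothing of $\CP^n$ given by a non-zero element. It is exotic by Theorem C.

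Let $E\to M$ be the smooth principal circle bundle with Euler class $x$. The circle action on $E$ is topologically conjugate to the Hopf action, since principal circle bundles are classified by their Euler classes. The tangent bundle of $E$ is stably the pullback of that of $M$. So, as a smoothing of $S^{2n+1}$, the manifold $E$ is classified by the composite
\[ S^{2n+1}\to\CP^n\to PL/O. \]
The first map is the attaching map of the top cell of $\CP^{n+1}$, and the second map extends over $\CP^{n+1}$. Hence the composite is null-homotopic, and $E$ is diffeomorphic to the standard sphere. The action is not smoothly conjugate to the Hopf action, because its orbit space $M$ is not diffeomorphic to $\CP^n$.
\end{proof}

\end{document}
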